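# Built to last: fully dynamic Steiner forest on node-weighted graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider node-weighted Steiner forest when terminal pairs are inserted and deleted, and only a few paths of the solution may change per update. For graphs with $n$ vertices and $k$ currently active pairs, we prove the following:

- There is a deterministic, polynomial-time, $O(\log k)$-competitive algorithm with $O(\log k)$ *worst-case* recourse. This ratio is optimal even offline, unless P = NP.
- There is a deterministic, polynomial-time, $O(\log^2 n\log k)$-competitive algorithm with *constant* amortized recourse.
- Every $O(\log k)$-competitive algorithm has amortized recourse $\Omega(\log k)$, even without deletions and with unbounded running time. Hence the first result is tight in both parameters.

To our knowledge, no polynomial-time algorithm with polylogarithmic ratio and recourse was known in the presence of deletions, even for node-weighted Steiner tree. Both algorithms justify a long-lived purchase by so many requests that a few deletions cannot make it wasteful.

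## 1 Introduction

In the *node-weighted Steiner forest* problem, we are given a graph with weights on its vertices and a set of terminal pairs. We look for a cheapest set of vertices whose induced subgraph connects every pair. In the *fully dynamic* setting the graph is fixed, and each update inserts or deletes one pair. After every update, we must hold a solution whose cost is within a factor $\rho$, the *competitive ratio*, of the current optimum. The number of changes made to the solution is the *recourse*. A single connection may need many vertices, so it is customary to count a shortest path as one change [GK14, LMST26].

The problem contains two basic problems in the study of recourse, edge-weighted Steiner tree and set cover. Table 1 summarizes the known guarantees.

| Problem | Updates | Ratio | Recourse | Reference |
|---|---|---|---|---|
| Edge-weighted tree | fully dynamic | $O(1)$ | $O(1)$ | [GK14, ST26] |
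| Edge-weighted forest | insertions | $O(1)$ | $O(\log k)$ amortized | [LMST26] |
| Set cover | fully dynamic | $O(\log k)$ | $O(1)$ sets, amortized | [GKKP17] |
| Non-metric facility location | fully dynamic | $O(\log^3 n)$ | $O(1)$ worst case | [MS26] |
| Node-weighted tree | fully dynamic | $O(\log^{11} n)$ † | $O(1)$ worst case | [MS26] |
| Node-weighted forest | insertions | $O(\log^2 n)$ | no removals | [BEV25] |
| Node-weighted forest | fully dynamic | $O(\log k)$ | $O(\log k)$ worst case | Theorem 1 |
| Node-weighted forest | fully dynamic | $O(\log^2 n\log k)$ | $O(1)$ amortized | Theorem 2 |

*Table 1. The entry † is obtained through directed Steiner tree. It is randomized, needs an oblivious adversary, and takes quasi-polynomial time.*

Recourse for Steiner tree goes back to Imase and Waxman [IW91]. A constant ratio with constant recourse was obtained first for insertions [MSVW16, GGK16], and then also for deletions [GK14]. For edge-weighted Steiner forest, a constant ratio with low recourse under insertions was achieved only recently [LMST26].

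With node weights, the offline ratio is $\Theta(\log k)$ [KR95, DS14]. Online algorithms that never remove anything were developed in [NPS11, HLP17], culminating in the $O(\log k\log n)$ randomized and $O(\log^2 n)$ deterministic ratios of [BEV25]. These algorithms cannot handle deletions. For a single root one can use the dynamic directed Steiner tree algorithms of [MS26], but on general graphs their polynomial-time ratios are polynomial in $k$.

This leaves open whether node-weighted Steiner problems can be maintained efficiently with polylogarithmic ratio and recourse. We show that they can, with no asymptotic loss against the offline ratio.

### 1.1 Our results

All our algorithms are deterministic, take polynomial time per update, and work against adaptive adversaries. None of the bounds on ratio or recourse depends on the range of the weights.

**Theorem 1.** *Fully dynamic node-weighted Steiner forest has an $O(\log k)$-competitive algorithm that makes $O(\log k)$ changes after every update.*

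If the ratio may depend on the size of the graph, the recourse can be made constant.

**Theorem 2.** *Fully dynamic node-weighted Steiner forest has an $O(\log^2 n\log k)$-competitive algorithm with $O(1)$ amortized recourse.*

The next theorem shows that the dependence on $n$ is unavoidable, and that the recourse in Theorem 1 cannot be improved.

**Theorem 3.** *For all integers $k\ge3$ and $\rho\ge1$, there are a node-weighted graph and a random sequence of $k$ insertions, all sharing one endpoint, with the following property. Every algorithm, possibly randomized, whose cost never exceeds $\rho$ times the optimum has expected amortized recourse*
$$\Omega\left(\frac{\log k}{\log(2+\rho/\log k)}\right).$$

The graph in Theorem 3 has size exponential in $k$. We leave open whether ratio $O(\log n)$ is possible with constant recourse, and whether the recourse in Theorem 2 can be made worst-case.

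The proof of Theorem 1 uses little about forests. In Appendix A we apply it to edge-weighted survivable network design.

### 1.2 Our techniques

For Theorem 1, we split the solution into layers. Layer $i$ has $O(2^i)$ paths and is replaced every $2^i$ updates. Its cost must therefore stay comparable to the optimum whichever $O(2^i)$ pairs are deleted. We do not ask a layer to connect any particular pairs. We only ask it to reduce the number of *components that separate a pair* to $O(2^i)$. An update changes this number by at most two. So whenever the greedy algorithm of [KR95] buys something for layer $i$, most of the components that justify the purchase survive for the lifetime of the layer. Each layer then costs only a constant times the optimum.

For Theorem 2, a pair must not travel through all the layers. We keep one online algorithm, a *filter*, for each price $\lambda=2^j$. A filter spends $O(\lambda\log n)$ per pair on average, and may reject pairs that it finds too expensive. This is a rent-or-buy decision: a path of length $r$ is bought once $r/\lambda$ rejected *witnesses* have gathered near its ends. Heavy vertices near the witnesses are selected by online set cover.

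An ordinary competitive guarantee for the filter would not suffice, because its rejections might be justified only by pairs that have since been deleted. We prove that *every subset* of the rejected pairs certifies a lower bound on its own optimum. This guarantee survives arbitrary deletions.

### 1.3 Related work

The closest work is that of Maharjan and Sharma [MS26] on dynamic directed Steiner tree. They rebuild greedy prefixes on a fixed calendar, and obtain $O(\log k)$ worst-case recourse on layered and planar digraphs. Related rebuilding schedules appear for set cover [BCP25] and submodular maximization [DFL+26], and go back to [BS80]. For non-metric facility location, [MS26] keep one online cover per price, let a client be served at one price and act as a witness at the next lower one, and reset stale covers. Section 6 uses this arrangement. Our contribution is to supply the layers and the filters for general node-weighted graphs and terminal pairs.

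Our filter adapts the rent-or-buy algorithm of Borst and Venzin [BV25]. That algorithm combines the witnesses of Umboh [Umb15] with a set cover instance on the heavy vertices at the boundaries of balls. The step that connects both endpoints to nearby centers originates in [BC97]. We prove everything that we need about the filter.

For constant recourse, [MS26] prove a polynomial lower bound on the ratio in terms of $k$. Theorem 3 covers all ratios. Its counting argument is a variant of the one for binomial dynamization in [BS80].

## 2 Preliminaries

### 2.1 Graphs and links

Let $G=(V,E)$ be connected, with $n\ge2$ vertices and rational weights $c_v\ge0$. Edge weights are modelled by subdividing edges. We assume that terminals have weight zero, which is arranged by moving each request to zero-weight pendant copies of its endpoints.

Let $d(u,v)$ be the least total weight of the inner vertices of a $u$–$v$ path, with $d(u,u)=0$. Then
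$$d(u,w)\le d(u,v)+c_v+d(v,w).$$
For $F\subseteq V$, let $d_F$ be the same distance after the weights in $F$ are set to zero. For a pair $p=(s,s')$ we write $d(p)=d(s,s')$.

A *link* is an unordered pair of distinct vertices, and stands for a shortest path between them. A set $H$ of links, with set of endpoints $V(H)$, has cost
$$\mathrm{cost}(H)=\sum_{v\in V(H)}c_v+\sum_{uv\in H}d(u,v).$$
This cost is monotone and subadditive. We say that $H$ *connects* a pair if both endpoints lie in one component of $(V,H)$.

For a set $A$ of pairs, $\mathrm{opt}(A)$ is the least weight of a vertex set $W$ such that $G[W]$ connects all pairs in $A$. This is also the least cost of a set of links connecting them. Note that $d(p)\le\mathrm{opt}(A)$ for $p\in A$.

### 2.2 The dynamic problem

Let $A_t$ be the set of active pairs after update $t$, with $A_t=\emptyset$ for $t\le0$. Let $k_t=|A_t|\le n^2/2$. The algorithm maintains a set $H_t$ of links connecting $A_t$, starting from $H_0=\emptyset$.

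The algorithm is $\rho$-*competitive* if $\mathrm{cost}(H_t)\le\rho\cdot\mathrm{opt}(A_t)$ for all $t$. Its recourse at step $t$ is $|H_t\triangle H_{t-1}|$. The *amortized* recourse is at most $r$ if, for every $t$, the first $t$ updates cause at most $rt$ changes.

Logarithms are to base two, and in asymptotic bounds $\log k$ stands for $\log(k_t+2)$.

## 3 A robust greedy algorithm

Let $A$ be a set of pairs and $X$ a set of links. A component of $(V,X)$ is *open* if it contains exactly one endpoint of some pair in $A$. Let $q(A,X)$ be the number of open components. Then $X$ connects $A$ exactly when $q(A,X)=0$. Each pair opens at most two components, so
$$q(A,X)\le q(A',X)+2|A\setminus A'|\qquad\text{for all }A'. \tag{1}$$

A *star* consists of a vertex $v$ and $\ell\ge2$ endpoints $u_1,\dots,u_\ell$ of pairs in $A$ that lie in distinct open components. We allow $v=u_1$. The *ratio* of the star is
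$$\frac1\ell\Big(c_v+\sum_i d(v,u_i)\Big).$$
Its links are the pairs $vu_i$ with $u_i\ne v$, and they cost at most $\ell$ times the ratio. A star of minimum ratio is found by trying every $v$ and $\ell$ and taking the $\ell$ nearest open components.

The following is the spider lemma of Klein and Ravi [KR95], in the form we need.

**Lemma 4.** *If $q=q(A,X)>0$, some star has ratio at most $\mathrm{opt}(A)/q$.*

*Proof.* Let $W$ be optimal for $A$. For each open component, identify in $G[W]$ all endpoints of pairs of $A$ that it contains into one *marked* vertex of weight zero. Every marked vertex is now connected to another one. Take an edge-minimal subgraph with this property. It is a forest, its leaves are marked, and every edge has exactly one marked vertex on one of its two sides.

Call a vertex *special* if it has degree at least three, or is marked and has degree two. Each tree has at most one special vertex. Otherwise, an edge between two of them would have at least two marked vertices on both sides.

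By averaging, some tree with $\ell\ge2$ marked vertices has weight at most $\ell\cdot\mathrm{opt}(A)/q$. If it has an unmarked special vertex, the $\ell$ paths from that vertex to the leaves give the required star. Otherwise, it consists of $\ell-1$ paths between marked vertices, with disjoint unmarked interiors. One of these has weight at most $2\,\mathrm{opt}(A)/q$, and gives a star with two terminals and $v=u_1$. ∎

For an integer $m\ge1$, the procedure $\mathsf{Greedy}(A,X,m)$ starts with $Y=\emptyset$. While $q(A,X\cup Y)>4m$, it adds to $Y$ the links of a minimum-ratio star for $A$ and $X\cup Y$. It then returns $Y$.

**Lemma 5.** *Let $Y=\mathsf{Greedy}(A,X,m)$ and $q_0=q(A,X)$. Then $|Y|\le2q_0$. Moreover, for every $A'$ with $|A\setminus A'|\le m$,*
$$\mathrm{cost}(Y)\le\frac{q_0}{m}\cdot\mathrm{opt}(A').$$

*Proof.* A star with $\ell$ terminals reduces the number of open components by at least $\ell-1\ge\ell/2$. So the values of $\ell$ sum to at most $2q_0$.

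Whenever a star is chosen, (1) gives $q(A\cap A',X\cup Y)>2m$. A star for $A\cap A'$ is also a star for $A$. By Lemma 4, the chosen star has ratio at most $\mathrm{opt}(A\cap A')/(2m)\le\mathrm{opt}(A')/(2m)$. Summing over the stars proves the bound. ∎

## 4 Logarithmic worst-case recourse

### 4.1 The algorithm

**Blocks.** A *block of level* $i\ge0$ is an interval of steps $I=(a,a+2^i]$, where $a\ge0$ is a multiple of $2^i$. Its parent $I^+$ is the block of level $i+1$ containing it. Its *planning time* is $\tau(I)=a-2^i$. Observe that
$$\tau(I)-\tau(I^+)\in\{2^i,2^{i+1}\}. \tag{2}$$

**Plans.** If $\tau(I)\le0$, let $X_I=Y_I=\emptyset$. Otherwise, right after update $\tau(I)$, we compute
$$Y_I=\mathsf{Greedy}\big(A_{\tau(I)},\,X_{I^+},\,3\cdot2^i\big),\qquad X_I=X_{I^+}\cup Y_I.$$
By (2), $X_{I^+}$ is known at that time. The set $X_I$ is the union of the *plans* $Y_J$ of $I$ and its ancestors.

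**Installing plans.** The *life* of $I$ consists of the $3\cdot2^i$ steps after $\tau(I)$. In the first third, we install the links of $Y_I$ at an even pace. The middle third is $I$ itself, and there all of $Y_I$ is installed. In the last third, we remove the links at an even pace.

**The patch.** At step $t$, let $I$ be the level-zero block $\{t\}$. Start with $P_t=\emptyset$. While some active pair is not connected by $X_I\cup P_t$, add that pair to $P_t$ as a link.

The solution $H_t$ is the union of $P_t$ and the installed parts of all plans.

### 4.2 The analysis

**Claim 6.** *Let $I$ have level $i$. Then $|Y_I|\le56\cdot2^i$. At every step $t$ in the life of $I$, we have $\mathrm{cost}(Y_I)\le\frac{28}{3}\mathrm{opt}(A_t)$.*

*Proof.* By the stopping rule of $\mathsf{Greedy}$, we have $q(A_{\tau(I^+)},X_{I^+})\le24\cdot2^i$. By (1) and (2), $q(A_{\tau(I)},X_{I^+})\le28\cdot2^i$. During the life of $I$, we have $|A_{\tau(I)}\setminus A_t|\le3\cdot2^i$. Now apply Lemma 5. ∎

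**Claim 7.** *If $I$ has level $i$, its life contains $t$, and $Y_I\ne\emptyset$, then $k_t>3\cdot2^i$.*

*Proof.* Since $\mathsf{Greedy}$ chose a star, $2|A_{\tau(I)}|\ge q(A_{\tau(I)},X_{I^+})>12\cdot2^i$. At most $3\cdot2^i$ pairs have been deleted since. ∎

**Claim 8.** *We have $|P_t|\le16$ and $\mathrm{cost}(P_t)\le16\,\mathrm{opt}(A_t)$.*

*Proof.* The block $I=\{t\}$ has planning time $t-2$. So (1) gives $q(A_t,X_I)\le12+4$. Each link of $P_t$ merges two open components and costs at most $\mathrm{opt}(A_t)$. ∎

*Proof of Theorem 1.* All ancestors of $\{t\}$ contain $t$, so their plans are fully installed at step $t$. Hence $H_t$ connects $A_t$.

By Claim 7, only $O(\log k)$ levels have a nonempty plan whose life contains $t$. Each level has at most three such plans, of which at most one is being installed and at most one is being removed. By Claim 6, each of these levels contributes at most $28\,\mathrm{opt}(A_t)$ to the cost and at most $112$ changes. By Claim 8, the patch contributes at most $16\,\mathrm{opt}(A_t)$ and $32$ changes.

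Finally, only levels with $12\cdot2^i<2k_t$ can receive a nonempty plan after update $t$. So each update takes polynomial time. ∎

## 5 An online prize-collecting filter

### 5.1 Background on online set cover

We use set cover in its hitting-set form, and the same request may be released many times. The lemma below follows the multiplicative updates and deterministic rounding of [AAA+09, BN09]. We include a proof because we need property (b) for each vertex separately.

**Lemma 9.** *Let $\lambda>0$. Let $\mathcal E$ be a nonempty family of subsets of $V$, known in advance, whose vertices all have weight at least $\lambda$. There is a deterministic online procedure that maintains a growing set $U\subseteq V$ with the following guarantee. If $N$ members of $\mathcal E$ are released, each disjoint from $U$ at the time of its release, then*

*(a) $c(U)=O(\log(2|\mathcal E|))\cdot\lambda N$, and*

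*(b) every vertex $v$ lies in at most $(c_v/\lambda)\log(2n+2)$ of the released sets, counted with multiplicity.*

*Proof.* We keep a vector $x$, initially zero, and maintain the invariant that $U$ meets every $S\in\mathcal E$ with $x(S)\ge1$. When $S$ is released, we have $x(S)<1$, and we set
$$x_v\leftarrow x_v+\frac{\lambda}{c_v}\Big(x_v+\frac1n\Big)\qquad\text{for all }v\in S.$$
This increases $c\cdot x$ by at most $2\lambda$. It also multiplies $x_v+1/n$ by $1+\lambda/c_v\ge2^{\lambda/c_v}$. Since $x_v<1$ before each such update, $v$ is updated at most $(c_v/\lambda)\log(n+1)+1$ times. This gives (b).

To maintain the invariant, we work in phases. The current phase has budget $B=4\lambda\cdot2^{\lceil\log N\rceil}$, where $N$ is the number of releases so far. Thus $c\cdot x\le B/2$, and the vertices of weight above $B$ carry $x$-mass at most $1/2$.

A phase starts with $U_B=\emptyset$ and $\hat x=0$. It raises one coordinate of $\hat x$ at a time, so that $\hat x$ follows $x$ on the vertices of weight at most $B$. With $\mu=2\ln(2|\mathcal E|)+1$, define
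$$\Phi=\sum_{S\in\mathcal E:\ S\cap U_B=\emptyset}e^{\mu\hat x(S)}\;+\;|\mathcal E|\cdot e^{(c(U_B)-2\mu\,c\cdot\hat x)/B}.$$

Suppose that $\hat x_v$ rises by $\delta$. If $v\in U_B$, then $\Phi$ does not increase. Otherwise, imagine adding $v$ to $U_B$ with probability $1-e^{-\mu\delta}\le\mu\delta$. The expectation of the sum is unchanged. Since $e^z-1\le2z$ on $[0,1]$, the last term is multiplied in expectation by at most
$$e^{-2\mu\delta c_v/B}\,(1+2\mu\delta c_v/B)\le1.$$
So one of the two outcomes does not increase $\Phi$, and we take it.

It follows that $\Phi\le2|\mathcal E|$ throughout. Every $S$ disjoint from $U_B$ therefore has $\hat x(S)<1/2$, and so $x(S)<1$. Also $c(U_B)\le(\mu+1)B$. Let $U$ be the union of the sets $U_B$ over all phases. The budgets sum to at most $16\lambda N$, which gives (a). ∎

### 5.2 The filter

A *filter with price* $\lambda$ receives a sequence of *offers*. Each offer is a pair $p$ with $d(p)\le n^2\lambda$, and pairs may repeat. The filter either accepts or rejects each offer. It maintains a growing set $F$ of bought vertices, which initially consists of the vertices of weight zero.

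**Scales and balls.** The *scales* are the numbers $r=2^h\lambda$ with integer $0\le h<2\log n$. For a vertex $u$ of weight zero and a scale $r$, we split the ball around $u$ into a heavy and a light part:
$$S_{u,r}=\{v: d(u,v)<r,\ c_v\ge r\},\qquad L_{u,r}=\{v:d(u,v)<r,\ c_v<r\}.$$
We run Lemma 9 on the family of all sets $S_{u,r}$, and add its set $U$ to $F$.

**Witnesses and centers.** For each scale we keep a multiset $W_r$ of *witnesses*, some of which are *promoted*. The set $Z_r$ of *centers* consists of the promoted witnesses of scale $r$ and the vertices of $U$ of weight at least $r$. Note that $Z_r\subseteq F$. A terminal $u$ is *anchored* at scale $r$ if $d(u,z)<6r$ for some $z\in Z_r$.

**Handling an offer $(s,s')$.** Let $D=d_F(s,s')$. If $D\ge12\lambda$, let $r$ be the scale with $12r\le D<24r$.

1. If $D<12\lambda$, buy a shortest $s$–$s'$ path for $d_F$, and **accept**.
2. Otherwise, if $s$ and $s'$ are both anchored at scale $r$, by centers $z$ and $z'$, buy a shortest $s$–$s'$ path for $d_F$. Also buy shortest paths from $s$ to $z$ and from $s'$ to $z'$, and **accept**.
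3. Otherwise, let $u\in\{s,s'\}$ be an endpoint that is not anchored, and add it to $W_r$. If at least $r/\lambda$ entries $w$ of $W_r$ now satisfy $d(u,w)<3r$, promote $u$. Release $S_{u,r}$ to the procedure of Lemma 9, and **reject**.

In step 3, the set $S_{u,r}$ is disjoint from $U$, because $u$ was not anchored. So Lemma 9 applies. Note also that we can test whether a pair would be accepted without changing the state of the filter.

**Claim 10.** *After $N$ offers, $c(F)=O(\log n)\cdot\lambda N$.*

*Proof.* Step 1 costs at most $12\lambda N$ in total, and $c(U)=O(\log n)\cdot\lambda N$ by Lemma 9(a).

An execution of step 2 at scale $r$ costs less than $36r$. Before it, $z$ and $z'$ are not connected in $G[F]$, since otherwise $D<12r$. After it, they are connected. So the pairs $zz'$ of scale $r$ form a forest on $Z_r$, and step 2 costs at most $36\sum_r r|Z_r|$ in total.

Promoted witnesses of scale $r$ are at distance at least $6r$ from each other, because a witness is not anchored when it is added. Witnesses have weight zero, so each entry of $W_r$ is at distance less than $3r$ from at most one of them. Hence at most $|W_r|\lambda/r$ witnesses are promoted at scale $r$, and
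$$\sum_r r|Z_r|\le\lambda\sum_r|W_r|+\sum_{v\in U}\ \sum_{r\le c_v}r\le\lambda N+2c(U).\qquad∎$$

**Claim 11.** *Every set $Q$ of rejected offers satisfies $\lambda|Q|=O(\log n)\cdot\mathrm{opt}(Q)$.*

*Proof.* Let $W^*$ be an optimal vertex set for the pairs in $Q$. Consider an offer in $Q$, with witness $u$ and scale $r$. A path in $G[W^*]$ from $u$ to its partner has weight at least $12r$. Take its shortest prefix of weight at least $r$. All vertices $v$ of this prefix have $d(u,v)<r$. Thus either $W^*$ meets $S_{u,r}$, or $c(W^*\cap L_{u,r})\ge r$.

By Lemma 9(b), at most $c(W^*)\log(2n+2)/\lambda$ offers are of the first kind.

For the second kind, fix $r$ and a vertex $v$. Any two terminals $u$ with $v\in L_{u,r}$ are at distance less than $3r$. When such a terminal is added to $W_r$ for the $(r/\lambda)$-th time, it is therefore promoted, and from then on all of them are anchored. So $v\in L_{u,r}$ holds for at most $r/\lambda$ entries $u$ of $W_r$.

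If $N_r$ offers of the second kind have scale $r$, it follows that $N_r\cdot r\le(r/\lambda)\,c(W^*)$. That is, $N_r\le c(W^*)/\lambda$. Summing over the $O(\log n)$ scales completes the proof. ∎

The set $F$ is internal to the filter. We now turn it into links.

**Claim 12.** *The filter can maintain a set of links of cost at most $c(F)$ that connects all accepted pairs. It inserts at most $14a$ links during its first $a$ acceptances, and changes no links on a rejection.*

*Proof.* We maintain a growing forest $T\subseteq G[F]$ and a set of *key* vertices of $T$, which includes all vertices of degree other than two. The key vertices cut $T$ into paths, and we keep one link for each path. These links cost at most $c(V(T))\le c(F)$. Making a vertex key replaces at most one link by two.

When $(s,s')$ is accepted, we add $s$ and $s'$ to $T$ if they are absent, and make them key. There is an $s$–$s'$ path in $G[F]$. While $s$ and $s'$ lie in different trees, this path has a subpath that joins two different trees and has no inner vertex in $T$. We add the subpath to $T$ and make its ends key.

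Each acceptance creates at most two trees, and each added subpath merges two trees. So at most $2a$ subpaths are added, and at most $6a$ vertices are made key. This inserts at most $2a+12a$ links. ∎

## 6 Constant amortized recourse

### 6.1 The algorithm

For every $j\in\mathbb Z$ we have a filter with price $2^j$. Only filters that have received an offer are stored. A pair with $d(p)=0$ gets a link of its own while it is active, at no cost, and we ignore such pairs below. The solution is the union of these links and the links of all filters.

**Placing a pair.** Let $j_0(p)=\lceil\log(d(p)/n^2)\rceil$. Let $j(p)$ be the least $j\ge j_0(p)$ whose filter would currently accept $p$. It is found within $O(\log n)$ tests, since filter $j$ accepts whenever $12\cdot2^j>d(p)$.

We offer $p$ to filter $j(p)$, which accepts it. If $j(p)>j_0(p)$, we also offer $p$ to filter $j(p)-1$, which rejects it. These offers are *live* until $p$ is deleted or placed again.

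**Handling an update.** If a pair is inserted, we place it. Then, after an insertion or a deletion, we repeat the following while some filter has fewer than a quarter of its offers live. We *reset* that filter: we remove its links, replace it by a fresh filter, and place again every pair that had a live offer in it.

### 6.2 The analysis

**Claim 13.** *If $m$ pairs have been inserted, at most $2m$ placements have been made. Each update causes polynomially many placements and resets.*

*Proof.* Let $P$ be the number of placements so far. They make at most $2P$ offers. A reset discards some number $N\ge1$ of offers and causes fewer than $N/4$ placements. No offer is discarded twice, so $P\le m+2P/4$.

Before update $t$, the filters hold at most $8k_{t-1}$ offers. The same count shows that the number $P'$ of placements in this update satisfies $P'\le1+(8k_{t-1}+2P')/4$. The number of resets is at most the number of discarded offers. ∎

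**Claim 14.** *After every update $t$, we have $\sum_{p\in A_t}2^{j(p)}=O(\log n\log k)\cdot\mathrm{opt}(A_t)$.*

*Proof.* Write $\mathrm{opt}=\mathrm{opt}(A_t)$ and assume $k_t\ge1$. A pair with $j(p)=j_0(p)$ has $2^{j(p)}\le2\,\mathrm{opt}/n^2\le\mathrm{opt}/k_t$. All pairs with $2^{j(p)}\le\mathrm{opt}/k_t$ together contribute at most $\mathrm{opt}$.

Every other pair has a live rejected offer in filter $j(p)-1$. The rejection implies $12\cdot2^{j(p)-1}\le d(p)\le\mathrm{opt}$. So for these pairs, $j(p)$ takes only $O(\log k)$ values. For each value $j$, apply Claim 11 to the live rejected offers of filter $j-1$. They belong to active pairs, so they contribute $O(\log n)\cdot\mathrm{opt}$. ∎

*Proof of Theorem 2.* After each update, every active pair has a live accepted offer and is connected by the links of that filter.

Each placement causes one acceptance. By Claims 12 and 13, the filters insert at most $28m$ links over $m$ insertions, and they cannot remove more than they insert. So the amortized recourse is constant. The running time per update is polynomial by Claim 13.

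After each update, at least a quarter of the offers of every filter are live. By Claims 10 and 12, the links of filter $j$ cost $O(\log n)\cdot2^j$ per live offer. The live offers of $p$ lie in filters $j(p)$ and $j(p)-1$. The total cost is therefore $O(\log n)\sum_p2^{j(p)}$, and Claim 14 completes the proof. ∎

## 7 The lower bound

### 7.1 The instance

Let $D=4\rho k$. The graph has a root $z$ and terminals $u_{i,a}$ for $i\in[k]$ and $a\in[D]$, all of weight zero. For every $\sigma\in[D]^k$ it has a *hub* of weight one, adjacent to $z$ and to $u_{1,\sigma_1},\dots,u_{k,\sigma_k}$.

We choose $\sigma$ uniformly at random, write $u_i=u_{i,\sigma_i}$, and insert the pair $(z,u_i)$ at step $i$. The optimum is one at every step.

### 7.2 The analysis

The *carriers* of a solution $H$ are the hubs in $V(H)$ and the links of positive length. Each adds at least one to the cost, so there are at most $\rho$ of them at any time.

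Every active terminal $u_i$ is an end of some link. If that link has positive length, we say that it *serves* $u_i$. Otherwise its other end is a hub adjacent to $u_i$, and that hub serves $u_i$. A carrier that disappears and later returns is treated as a new carrier. Thus each carrier is present during an interval of steps, which begins with its *birth*.

Call step $i$ *lucky* if $u_i$ is adjacent to a hub in $V(H_{i-1})$, or is an end of a positive-length link of $H_{i-1}$. At most $2\rho$ of the $D$ choices of $\sigma_i$ make step $i$ lucky. So with probability at least $1/2$, no step is lucky. We assume this from now on. Then $u_i$ is only ever served by carriers born at step $i$ or later.

Let $m_i$ be the number of carriers that serve $u_i$ during steps $i,\dots,k$. For each such carrier, the serving link was inserted during the lifetime of the carrier. One insertion accounts for at most two terminals. Hence the total recourse is at least $\frac12\sum_i m_i$.

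**Claim 15.** *For every integer $m\ge0$, at most $\binom{\rho+m}{m}-1$ terminals have $m_i\le m$.*

*Proof.* We prove this for any interval of steps and any family of carriers with two properties. First, at most $\rho$ carriers are present at a time. Second, each terminal inserted in the interval is served, from its insertion to the end of the interval, by carriers born no earlier than its insertion. We use induction on $\rho+m$. If $\rho=0$, $m=0$, or the interval is empty, there are no such terminals.

Among the carriers present at the last step, take the one born first, say at step $b$.

A terminal inserted before $b$ is served at the last step by a carrier born at step $b$ or later. If it uses at most $m$ carriers, it thus uses at most $m-1$ before step $b$. By induction, there are at most $\binom{\rho+m-1}{m-1}-1$ such terminals.

A terminal inserted after $b$ uses only carriers born after $b$. At most $\rho-1$ of these are present at any time. By induction, at most $\binom{\rho+m-1}{m}-1$ such terminals use at most $m$ carriers.

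Adding one for the terminal inserted at step $b$ proves the claim. ∎

*Proof of Theorem 3.* Put $L=\ln(k/2)$, $x=\rho/L$, $y=\ln(2+x)$, $\mu=L/(8y)$ and $m=\lfloor\mu\rfloor$. We show that $\binom{\rho+m}{m}\le k/2$. This is clear for $m=0$.

For $m\ge1$, use $\binom{\rho+m}{m}\le(e(1+\rho/m))^m$, whose right-hand side increases with $m$. Since $1+\rho/\mu=1+8xy\le8(2+x)^2$ and $y\ge\ln2$, we get
$$\ln\binom{\rho+m}{m}\le\mu\,(1+\ln8+2y)\le8y\mu=L.$$

By Claim 15, at least $k/2$ terminals have $m_i>\mu$. So with probability at least $1/2$, the total recourse is at least $k\mu/4$. The expected amortized recourse is at least $\mu/8$, which is the claimed bound. ∎

## Appendix A Survivable network design

Here the weights are on the edges, and a request $p=(s,s',\kappa)$ asks for $\kappa$ edge-disjoint $s$–$s'$ paths. We assume that these exist in $G$, and call such a system of paths a *route* for $p$. The algorithm stores at least one route for every active request and pays for the union of all stored routes. The recourse is the number of routes added or removed.

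**Theorem 16.** *Fully dynamic survivable network design has a deterministic, polynomial-time, $O(\log k)$-competitive algorithm with $O(\log k)$ worst-case recourse, for arbitrary requirements $\kappa$.*

*Proof.* We run the algorithm of Section 4 with routes in place of links. Let $q(A,X)$ be the number of requests in $A$ that have no route in $X$. It satisfies (1) and is at most $|A|$.

We replace $\mathsf{Greedy}(A,X,m)$ as follows. If $q(A,X)\le4m$, return the empty set. Otherwise, solve the following variant of the prize-collecting relaxation of [HKKN12]. Minimize $c\cdot x$ over $x\in[0,1]^E$ and values $z_p\in[0,1]$ for the requests without a route, subject to two conditions:

- $\sum_p z_p\le m$;
- every such request $p=(s,s',\kappa)$ has an $s$–$s'$ flow of value $\kappa(1-z_p)$ that uses at most $\min\{x_e,1-z_p\}$ on each edge $e$.

If $|A\setminus A'|\le m$, an optimal solution for $A'$ gives a feasible point, with $z_p=1$ exactly for $p\notin A'$. So the value of the program is at most $\mathrm{opt}(A')$.

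For a request with $z_p\le1/2$, dividing its flow by $1-z_p$ shows that the capacities $\min\{1,2x_e\}$ support a flow of value $\kappa$. Jain's algorithm [Jai01] finds in polynomial time a subgraph that meets given edge-connectivity requirements, at cost at most twice that of any fractional solution in $[0,1]^E$. Apply it to the requests with $z_p\le1/2$, and return one route for each of them in the resulting subgraph.

The returned set $Y$ satisfies $|Y|\le q(A,X)$ and $q(A,X\cup Y)\le2m$. It costs at most $4\,\mathrm{opt}(A')$. These bounds give Claims 6 and 7 as before. The patch consists of a cheapest route, found by minimum-cost flow, for each of the at most $16$ remaining requests. This gives Claim 8, and the proof of Theorem 1 applies unchanged. ∎
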